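\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Robust estimation of mixtures of many regressions with random covariates: the polynomial-time breakdown point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An estimator for mixtures of linear regressions with Gaussian covariates is constructed, whose running time is polynomial in both the dimension and the number of groups, and which resists almost the largest possible fraction of outliers. For every fixed $\gamma>0$, it finds each regression of weight at least $w$ after an adversary has replaced a fraction of order $w^{1+\gamma}$ of the sample by arbitrary points, bad leverage points included. No estimator resists a fraction $2w$. The covariance of the covariates is unknown, no starting value is needed, and the other components are arbitrary in number, slope and error variance. When the slopes are separated by a constant multiple of the noise level, the number of groups is recovered and the bias is nearly optimal. We also show that the loss in the exponent cannot be removed. At contamination $w^{1+o(1)}$ the problem is still statistically solvable, but every statistical query algorithm has superpolynomial complexity. The estimator combines trimming under a moment constraint with a rule that extracts a descent direction from moments whose order is an arbitrarily small multiple of $\log(1/w)$.
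\end{abstract}

\section{Introduction}

Mixtures of regressions describe a population made of unobserved groups, in each of which a response depends linearly on some covariates \citep{DC88,DV89}. A small group is easily hidden by a few anomalous observations, especially if these are outlying in the covariates. This paper asks how many such observations can be tolerated when a group of weight $w$ has to be found in polynomial time.

Trimming is the standard protection \citep{Ney07,GE10}. To deal with bad leverage points, \citet{GE15} added a Gaussian model for the covariates and constraints on the scatter parameters. They proved that their estimator exists and converges to the maximizer of a population criterion. That this maximizer is near the true parameters is left there as a conjecture, and the estimator is computed by local iterations from random starts. What one would like is a procedure that provably finishes in reasonable time and provably returns the true regressions, for many covariates, many groups and any placement of the outliers.

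Even for clean data this has been achieved only recently. Let $d$ be the dimension and $G$ the number of groups. The dependence of the running time on $G$ was exponential in \citet{LL18}, subexponential in \citet{CLS20} and quasi-polynomial in \citet{DK20}. \citet{DK25} estimated the density in time polynomial in $d$ and $G$ at a fixed noise level, and asked for a polynomial-time estimator of the parameters. \citet{CQW26}, the work closest to ours, estimate the density in polynomial time at every noise level. They recover the slopes exactly when there is no noise, and otherwise within a polynomial multiple of the noise level. They assume standard normal covariates, a common error variance and no outliers.

The known guarantees in the presence of outliers are not polynomial in $G$. Iterated least trimmed squares resists corrupted responses, but its global version takes time exponential in $G$ \citep{SS19}. The robust algorithm of \citet{BDJ22} for Gaussian mixtures is polynomial only for fixed $G$. List decoding treats everything outside one group as contamination \citep{KKK19,RY20}. The exponent of $d$ then grows with $1/w$, and for statistical query algorithms it has to \citep{DKPPS21}.

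We prove that, for every fixed $\gamma>0$, a contamination level of order $w^{1+\gamma}$ can be handled in time polynomial in $d$ and $1/w$. For $G$ groups of equal size this level is $G^{-1-\gamma}$, whereas a level of order $1/G$ defeats every estimator. The error is a constant multiple of the noise level, and smaller for separated groups; this improves on the polynomial multiple above even for clean data. We then prove that no statistical query algorithm of polynomial complexity works at level $w^{1+o(1)}$. In this sense the polynomial-time breakdown point is $w^{1+o(1)}$.

Several ingredients come from earlier work. Fourier weights on the residuals were used by \citet{CLS20}, and bounded weights by \citet{CQW26}. Moment tensors were compressed one order at a time by \citet{LiuLi22} and \citet{DK25}; the complex form used below also appears in \citet{Zhou26}. Lists of candidates that are repeatedly improved and pruned occur in \citet{DK20}, \citet{DDWZ26} and \citet{CQW26}. Trimming by convex moment constraints follows \citet{DKK19} and \citet{KS17}. Random contractions and reweightings of tensors are used by \citet{MSS16}, \citet{BKS17} and \citet{Zheng26}, and lower bounds by moment matching go back to \citet{DKS17}. The new point in the algorithm is that moments of order $a\log(1/w)$, with $a$ arbitrarily small, already give a descent direction, and that they need only be known to an accuracy slightly below $w$. The new point in the lower bound is that the other groups and the outliers share the work of hiding the target.

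Section~\ref{s:model} introduces the model. Section~\ref{s:main} states the results and describes the algorithm. Section~\ref{s:disc} discusses the roles of the constraint and of the contamination level, Section~\ref{s:ex} gives two examples, and Section~\ref{s:end} lists what remains open. The proofs are in the Appendix.

\section{Mixtures of regressions with random covariates}\label{s:model}

Let $\mu$ be any probability law on $\R^d\times[0,\infty)$ and let $\Sigma$ be positive definite. Both are unknown. An observation $(X,Y)$ is generated by
\begin{equation}\label{model}
Y=\beta^\top X+s\,\xi,\qquad (\beta,s)\sim\mu,\quad X\sim N_d(0,\Sigma),\quad \xi\sim N(0,1),
\end{equation}
with $(\beta,s)$, $X$ and $\xi$ independent. A law $\mu$ with $G$ atoms gives the usual heteroscedastic mixture. Letting $s$ vary inside a group gives Student or Laplace errors.

In \eqref{model} all groups share one centred covariate law and have no intercept. This is narrower than the Cluster Weighted Model of \citet{GE15}. Some restriction is needed, because that model contains all Gaussian mixtures in $\R^{d+1}$, for which \citet{DKS17} proved a statistical query lower bound $d^{\Omega(G)}$.

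Slopes are compared in the norm $|b|_\Sigma=(b^\top\Sigma b)^{1/2}$. Put
\[
\omega(b,r)=\mu\big\{(\beta,s):\ |\beta-b|_\Sigma^2+s^2\le r^2\big\}.
\]
This is the weight of the components in which the predictor $b^\top X$ has mean squared error at most $r^2$.

A sample of size $n$ is \emph{$\eps$-contaminated} if it arises as follows. First $n$ independent observations are drawn from \eqref{model}. Then an adversary, who sees them and knows $\mu$ and $\Sigma$, replaces at most $\eps n$ of them by arbitrary points of $\R^{d+1}$.

\subsection{Two difficulties}

The first difficulty is the search. Second moments reveal at best the span of the slopes, and exploring a space of dimension $G$ takes exponential time. The fast methods for clean data therefore use moments whose order grows with $G$.

The second difficulty is that high moments are sensitive to leverage points. A group of weight $w$ contributes about $w$ to a normalized moment. If only the variance of the statistic is controlled, outliers can move it by $\sqrt\eps$, which limits $\eps$ to $w^2$ at best. Controlling more than the variance brings $\sqrt\eps$ down towards $\eps$, but at the price of a factor exponential in the order of the moment. So the order must be large enough for the search and small enough for robustness. We show that both requirements can be met.

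\section{Trimmed moment descent}\label{s:main}

\subsection{Problem statement}

We are given a weight $w\in(0,1]$, a noise level $\sigma$, a radius $R\ge\sigma>0$ and a bound $\eps$ on the contamination. We want a short list that approximates every $b$ with $|b|_\Sigma\le R$ and $\omega(b,\sigma)\ge w$, and that contains no spurious regression. The size of the problem is measured by
\[
\Phi=\frac d\eps\,\log\frac{2R}\sigma .
\]
We count operations on real numbers. Elementary functions, Gaussian draws and spectral decompositions of matrices of polynomial size are allowed.

For the lower bound we use the statistical query model \citep{Kea98,FGRVX17}. An algorithm in this model has access to a law $Q$ by choosing, adaptively, functions $f$ with values in $[-1,1]$. For each of them it receives an arbitrary number within a given \emph{tolerance} of $\E_Qf$. The number of queries plays the part of running time, and the inverse square of the tolerance that of sample size.

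\subsection{Theoretical results}

\begin{proposition}\label{p1}
For every $\gamma\in(0,1]$ there are constants $c,C,C_1>0$ and a randomized procedure with the following property. Let $0<\eps\le cw^{1+\gamma}$. Given $w,\sigma,R,\eps$ and an $\eps$-contaminated sample of size $n\ge\Phi^C$ from any model \eqref{model}, the procedure performs at most $n^C$ operations and returns a list $\cL$. With probability at least $3/4$:
\begin{enumerate}
\item[(i)] for every $b^*$ with $|b^*|_\Sigma\le R$ and $\omega(b^*,\sigma)\ge w$, some $b\in\cL$ has $|b-b^*|_\Sigma\le C_1\sigma$;
\item[(ii)] every $b\in\cL$ has $\omega(b,C_1\sigma)\ge cw^{1+\gamma}$;
\item[(iii)] $\cL$ has at most $1/(cw^{1+\gamma})$ elements.
\end{enumerate}
One can take $C_1$ of order $\{\gamma^{-1}\log(2/\gamma)\}^{1/2}$.
\end{proposition}

With $\eps=cw^{1+\gamma}$, the cost is polynomial in $d$, $1/w$ and $\log(2R/\sigma)$. No separation is assumed, and nothing is assumed about the rest of $\mu$. When the groups are separated, the list can be reduced to one accurate estimate per group.

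\begin{proposition}\label{p2}
For every $\gamma\in(0,1]$ there are $c,C>0$ such that the following holds. Suppose that $\mu=\sum_{g=1}^G\pi_g\mu_g$, where $\mu_g$ is a probability law on $\{\beta_g\}\times[0,\sigma]$ and
\[
\pi_g\ge w,\qquad |\beta_g|_\Sigma\le R,\qquad |\beta_g-\beta_{g'}|_\Sigma\ge C\sigma\quad(g\ne g').
\]
Let $0<\eps\le cw^{1+\gamma}$. From an $\eps$-contaminated sample of size $n\ge\Phi^C$, and without knowledge of $G$, one can compute in $n^C$ operations a list which, with probability at least $3/4$, has exactly $G$ elements and satisfies, after relabelling,
\[
|\hat\beta_g-\beta_g|_\Sigma\le C\sigma\,\frac{\eps^{1-\gamma/4}}{w}\qquad(1\le g\le G).
\]
\end{proposition}

A bias of order $\sigma\eps/w$ is unavoidable (Section~\ref{s:cont}), so this bound is optimal up to an arbitrarily small power of $\eps$.

The exponent $C$ in Proposition~\ref{p1} depends on $\gamma$. The last result shows that, for statistical query algorithms, it has to grow without bound as $\gamma\to0$.

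\begin{proposition}\label{p3}
For every integer $M\ge1$ there are $\gamma,C,w_0>0$ such that the following holds for all $w\le w_0$. There is a dimension $d\le C\log(1/w)$ and, for each unit vector $u\in\R^d$, a mixing law $\mu_u$ and a law $Q_u$ on $\R^{d+1}$ such that:
\begin{enumerate}
\item[(i)] $\mu_u$ gives weight at least $w$ to the point $\beta=(1-w^2)^{1/2}u$, $s=w$;
\item[(ii)] $Q_u$ is within total variation distance $w^{1+\gamma}$ of the model \eqref{model} with $\mu=\mu_u$ and $\Sigma=I$;
\item[(iii)] for every randomized algorithm that makes at most $w^{-M}$ queries of tolerance $w^M$ and returns at most $w^{-M}$ vectors, there are a vector $u$ and valid answers for $Q_u$ under which the probability of returning a vector within distance $1/2$ of $(1-w^2)^{1/2}u$ is at most $5w$.
\end{enumerate}
\end{proposition}

By (ii) and a coupling, a large sample from $Q_u$ is $2w^{1+\gamma}$-contaminated with high probability. Since $M$ is arbitrary, no statistical query algorithm with complexity polynomial in $d/w$ attains the conclusion of Proposition~\ref{p1} at a level $\eps=w^{1+o(1)}$.

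\subsection{Algorithm}\label{s:alg}

We may replace $w$ by $\min\{w,w_0\}$, for a small constant $w_0=w_0(\gamma)$, and take $c\le w_0^{1+\gamma}$. So assume $w\le w_0$ and $\eps\le w^{1+\gamma}$. Let $q$ be the smallest even integer with $q\ge8/\gamma$, and put
\begin{gather*}
a=\frac{\gamma}{2\log(30000\,q)},\qquad K=\frac2a+9,\qquad L=e^{K+3},\qquad \kappa=\frac1{3L},\\
\lambda=(1-\kappa^2/4)^{1/2},\qquad A=(2K)^{1/2}.
\end{gather*}
Let $T$ be the smallest integer with $(2A+1)\lambda^T\le1/2$. All these numbers depend only on $\gamma$. The order of the moments and their required accuracy are governed by
\[
t=\lfloor a\log(1/w)\rfloor,\qquad \eta=5000^{-t}w .
\]
For small $w_0$ we have $t\ge1$, hence $t\ge(a/2)\log(1/w)$, and so
\begin{equation}\label{eta}
w^{1+\gamma/2}\le\eta,\qquad 1/\eta\le e^{Kt}.
\end{equation}

\begin{enumerate}
\item[1.] \emph{Initialization.} Compute the robust covariance estimate $\hat\Sigma$ of \citet{DKK17} from the covariates, and put $x_i=\hat\Sigma^{-1/2}X_i$ and $y_i=Y_i$. Double $\sigma$ and $R$, to allow for the change of norm. The slopes found below are multiplied by $\hat\Sigma^{-1/2}$ at the end. Attach to each observation an independent $z_i\sim N_d(0,I)$, and write $Z=x+\mathrm iz\in\mathbb C^d$. Set $\cL=\{0\}$ and $r_0=\max\{R,4\sigma\lambda^{-T}\}$.

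\item[2.] \emph{Trimmed means.} All expectations below are of the form $\E[\chi p]$. Here $\chi$ is the cosine or sine of $\tau(y-b^\top x)$, and $p$ is a vector of at most $D=(d/\eta)^2$ polynomials in $(x,z)$ of degree $m\le2t$. They are estimated as follows. Put
\[
\Psi=p^{\otimes q/2},\qquad \Lambda=2\cdot3^{qm/2},\qquad B=(2\cdot6^mD/\eps)^{1/2}.
\]
Let $H$ be the expectation of $\Psi\Psi^\top$ for standard normal $(x,z)$. Compute by simulation a matrix $\hat H\succeq0$ with $\Lambda\|\hat H-H\|\le1$. Choose weights $\alpha_i\in[0,1]$, equal to zero whenever $|p_i|>2B$, subject to
\begin{equation}\label{constraint}
\frac1n\sum_{i=1}^n\alpha_i\Psi_i\Psi_i^\top\preceq\Lambda\hat H+2I,
\end{equation}
whose average is within $\eps$ of the largest possible. This is a semidefinite program. The estimate is $n^{-1}\sum_i\alpha_i\chi_ip_i$.

\item[3.] \emph{Rounds.} Let $J$ be the number of integers $k\ge0$ with $2^{-k}\lambda^Tr_0\ge4\sigma$. Round $k=0,\dots,J-1$ has $T$ stages. In stage $l=0,\dots,T-1$, Steps 3.1 and 3.2 are applied with $r=2^{-k}\lambda^lr_0$ to each $b$ that is in the list when the stage begins. The round ends with Step 3.3, for $r=2^{-k}\lambda^Tr_0$. In all three steps $\tau=\sqrt t/r$ and $\chi=\cos\{\tau(y-b^\top x)\}$.
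\begin{enumerate}
\item[3.1.] \emph{Compression.} Start from $U_0=1$. For $j=1,\dots,t$, put $V_j=U_{j-1}\otimes I_d$ and
\begin{equation}\label{pj}
p^{(j)}=\{(2j)!\}^{-1/2}\,\mathrm{Re}\big[(V_jZ^{\otimes j})(V_jZ^{\otimes j})^\top\big].
\end{equation}
Estimate the symmetric matrix $(-1)^j\E[\chi p^{(j)}]$. Let the rows of $O_j$ be orthonormal eigenvectors of the estimate, for all its eigenvalues above $2\eta$, and put $U_j=O_jV_j$.
\item[3.2.] \emph{Contraction.} Draw $j$ uniformly from $\{1,\dots,t\}$, and draw independent standard normal vectors $\zeta_0$ and $\zeta_i$, $1\le i\le t$, $i\ne j$. Define $v\in\R^d$ by
\begin{equation}\label{v}
\ip v h=\zeta_0^\top U_t(\zeta_1\otimes\dots\otimes\zeta_{j-1}\otimes h\otimes\zeta_{j+1}\otimes\dots\otimes\zeta_t),\qquad h\in\R^d.
\end{equation}
If $v\ne0$, add $b+(\kappa r/2)\,v/|v|$ to the list. Repeat this $\lceil e^{16L^2t}\log(100TJ/w)\rceil$ times, and keep $b$ as well.
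\item[3.3.] \emph{Pruning.} Delete each $b$ for which the estimate of $\E\chi$ is below $3\eta$. Among the other points, keep a maximal subset with mutual distances greater than $2Ar$.
\end{enumerate}

\item[4.] \emph{Output.} Return the list. For Proposition~\ref{p2}, apply first the correction described in Part C of the Appendix.
\end{enumerate}

The run is abandoned if some $O_j$ has more than $1/\eta$ rows, or if a pruned list has more than $1/\eta$ elements. The matrices $U_j$ have $d^j$ columns and are never formed. They are only applied to product tensors, through the recursion
\[
U_j(h_1\otimes\dots\otimes h_j)=O_j\big[U_{j-1}(h_1\otimes\dots\otimes h_{j-1})\otimes h_j\big].
\]

\section{Constraints and contamination}\label{s:disc}

\subsection{Effect of the constraint}

Since $|\chi|\le1$, an outlying response does bounded damage, and the weights $\alpha_i$ do not depend on the responses. The constraint \eqref{constraint} is aimed at leverage points. It bounds the $q$-th moment of every linear combination of the coordinates of $p$, and this reduces the bias to order $(6q)^t\eps^{1-1/q}$ in any dimension.

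We first take $q$ large, so that $\eps^{1-1/q}$ is below $w$ by a power of $w$. We then take $a$ small, so that $(6q)^t$ does not use up this margin. Moments of such a low order are not asked to isolate a slope. They only give, with inverse polynomial probability, a direction whose correlation with the correct one is at least the constant $\kappa$. This is enough, because a constant number of such moves halves the distance to the target, after which the list is pruned. The price is an exponent $C$ that, in our proof, grows exponentially with $\gamma^{-1}\log(2/\gamma)$.

\subsection{Effect of the contamination level}\label{s:cont}

At level $\eps=2w$ the adversary can, with high probability, replace all the observations of a group of weight $w$ by draws from the other groups. No estimator can then locate that group. Likewise, moving the slope of a group with weight $w$ and $s=\sigma$ by $\sigma\eps/(2w)$ changes the law of $(X,Y)$ by at most $\eps/2$ in total variation. This gives the lower bound on the bias mentioned after Proposition~\ref{p2}.

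At level $\eps=w/20$ the problem is solvable by exhaustive search. Take $\Sigma=I$. By Lemma~\ref{l1},
\[
\E\cos\{(Y-b^\top X)/\sigma\}=\int\exp\{-(|\beta-b|^2+s^2)/(2\sigma^2)\}\,d\mu .
\]
With polynomially many contaminated observations, the sample mean is within $0.15w$ of this quantity uniformly over $|b|\le R$. Accept $b$ if the sample mean is at least $0.4w$. Every $b$ with $\omega(b,\sigma)\ge w$ is accepted. Every accepted $b$ has $\omega(b,r)\ge w/8$ for $r=\sigma\{2\log(8/w)\}^{1/2}$, so a maximal set of accepted points at mutual distances above $2r$ has at most $8/w$ elements. In particular, the instances of Proposition~\ref{p3} are statistically easy, and the obstacle there is computational.

\section{Examples}\label{s:ex}

\subsection{Many groups without noise}

Consider $G$ distinct slopes with equal weights and no noise. Proposition~\ref{p2} applies with any $\sigma$ that is a small enough multiple of the separation. Hence all slopes are recovered to any prescribed accuracy under a fraction $cG^{-1-\gamma}$ of arbitrary outliers. The cost is polynomial in $d$, $G$ and the number of digits of $R/\sigma$.

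\subsection{Heavy-tailed errors}

Suppose that the errors in each group follow a Student law, with their own scale and degrees of freedom. Let $\sigma$ bound the median of $s$ in every group. Then $\omega(\beta_g,\sigma)\ge\pi_g/2$, and Proposition~\ref{p1} applies with $w=\min_g\pi_g/2$. By (i) and (ii), every slope is within $C_1\sigma$ of the list, and every element of the list is within $C_1\sigma$ of a slope. The errors need not have a finite mean.

\section{Concluding remarks}\label{s:end}

For mixtures of regressions with a common Gaussian design, a group of weight $w$ can be found in polynomial time at every contamination level $w^{1+\gamma}$. For statistical query algorithms this is no longer true at level $w^{1+o(1)}$, although the statistical limit is of order $w$.

The result is a theoretical one. The polynomials are large, and we make no claim about practical performance. The lower bound concerns statistical query algorithms, and its instances contain a continuum of light, noisy components. For finite mixtures in which every group is heavy and has little noise, we do not know whether the range between $w^{1+o(1)}$ and a constant multiple of $w$ is tractable. Group-specific intercepts are not covered either, since they destroy the positivity of the matrices $M_j$ on which the proof rests.

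\section*{Appendix}

Part A contains four lemmas, from which Propositions~\ref{p1} and~\ref{p2} are derived in Parts B and C. Parts D and E are devoted to Proposition~\ref{p3}. We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms. We use Gaussian hypercontractivity \citep[Chapter 5]{Jan97}: a polynomial $f$ of degree at most $m$ in standard normal variables satisfies
\begin{equation}\label{hyper}
\|f\|_q\le(q-1)^{m/2}\|f\|_2\qquad(q\ge2).
\end{equation}

\subsection*{Part A: Preliminary results in view of Proposition \ref{p1}}

Theorem 3.3 of \citet{DKK17} concerns samples of size $n\ge(d/\eps)^2\,\mathrm{polylog}(d/\eps)$ from $N_d(0,\Sigma)$, in which an adversary replaces a Binomial$(n,\eps)$ number of points. It gives a polynomial-time estimator with $\|\Sigma^{-1/2}\hat\Sigma\Sigma^{-1/2}-I\|_F=O(\eps\log(1/\eps))$, with probability at least $9/10$. We apply it at level $2\eps$, so that the binomial number exceeds $\eps n$ with probability at least $0.99$.

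Write a clean covariate as $X=\Sigma^{1/2}x^0$. Then $x=Wx^0$ with $W=\hat\Sigma^{-1/2}\Sigma^{1/2}$. With probability at least $0.89$,
\begin{equation}\label{white}
\|WW^\top-I\|_F\le\eps_1:=C_0\,\eps\log(1/\eps)\le1/2,
\end{equation}
where $C_0$ is an absolute constant. On this event the Euclidean norm of a slope in the new coordinates is within a factor $2$ of its norm $|\cdot|_\Sigma$ in the old ones. From now on, slopes, $\mu$ and $\omega$ refer to the new coordinates and the Euclidean norm, and $\sigma$ and $R$ to their doubled values.

For fixed $W$, let $\tilde P$ be the law of a clean triple $(x,y,z)$. Let $P$ be the law in which $x$ is exactly standard normal and the conditional law of $(y,z)$ given $x$ is the same. Their expectations are $\tilde\E$ and $\E$. The density $\varrho=d\tilde P/dP$ depends only on $x$. If $\delta_1,\dots,\delta_d$ are the eigenvalues of $WW^\top-I$, then $\E\varrho^2=\prod_l(1-\delta_l^2)^{-1/2}\le1+2\eps_1^2$. Therefore
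\begin{equation}\label{rho}
\|\varrho\|_2\le2,\qquad\|\varrho-1\|_2\le2\eps_1 .
\end{equation}

Given $b$ and $\tau$, put
\[
u=\tau(\beta-b),\qquad \varphi=e^{-(|u|^2+\tau^2s^2)/2},\qquad
M_j=\frac1{\sqrt{(2j)!}}\int\varphi\,u^{\otimes j}(u^{\otimes j})^\top d\mu .
\]
The algorithm uses three kinds of vector $p$: the constant $1$, the vector $x$, and the matrices \eqref{pj}. Their degrees are $m=0$, $1$ and $2j$. Note that $U_j$ and $V_j$ always have orthonormal rows.

\begin{lemma}\label{l1}
With $\phi=\tau(y-b^\top x)$,
\[
\E\cos\phi=\int\varphi\,d\mu,\qquad \E[x\sin\phi]=\int\varphi\,u\,d\mu,\qquad (-1)^j\E[p^{(j)}\cos\phi]=V_jM_jV_j^\top .
\]
Moreover $\operatorname{tr}M_j\le1$, and $\|\ip vp\|_2\le2^{m/2}$ for each of the three kinds of $p$ and each unit vector $v$.
\end{lemma}

\begin{proof}
Given $(\beta,s)$ we have $\phi=u^\top x+\tau s\xi$. A Gaussian integral gives $\E[e^{\pm\mathrm i\phi}e^{h^\top Z}\mid\beta,s]=\varphi\,e^{\pm\mathrm ih^\top u}$ for $h\in\R^d$. Comparing coefficients, $\E[e^{\pm\mathrm i\phi}Z^{\otimes m}\mid\beta,s]=\varphi\,(\pm\mathrm iu)^{\otimes m}$, and the three identities follow. The bound on the trace follows from $|u|^{4j}/(2j)!\le e^{|u|^2}$.

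The last claim is clear for $p=1$ and $p=x$. For \eqref{pj} we have $\ip v{p^{(j)}}=\mathrm{Re}\ip F{Z^{\otimes m}}/\sqrt{m!}$, where $F$ is a real tensor with $|F|\le1$. Since $\E ZZ^\top=0$ and $\E Z\bar Z^\top=2I$, Wick's formula expresses $\E|\ip F{Z^{\otimes m}}|^2$ as $2^m$ times the sum of the inner products of $F$ with its $m!$ permutations. This is at most $2^mm!$.
\end{proof}

\begin{lemma}\label{l2}
There is an absolute constant $C_2$ such that, if $n\ge\Phi^C$ with $C=C(\gamma)$ large enough, the following holds with probability at least $0.85$. The bound \eqref{white} is satisfied, and every estimate computed in Step 2 is within Euclidean distance $C_2q(6q)^{m/2}\eps^{1-1/q}$ of $\E[\chi p]$.
\end{lemma}

\begin{proof}
\emph{Moments.} By \eqref{hyper} and Lemma~\ref{l1}, $\E\ip vp^q\le(2q)^{qm/2}$ for unit $v$. Put $\Gamma=3(6q)^{m/2}$. Testing against $v^{\otimes q/2}$ shows that, for any positive measure $\nu$,
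\begin{equation}\label{cert}
\int\Psi\Psi^\top d\nu\preceq\Lambda H+3I\quad\Longrightarrow\quad\int\ip vp^q\,d\nu\le2(6q)^{qm/2}+3\le\Gamma^q .
\end{equation}
By \eqref{rho} and \eqref{hyper}, a polynomial $f$ of degree $m'$ in $(x,z)$ has $\tilde\E f^2\le2\|f\|_4^2\le2\cdot3^{m'}\E f^2$. Hence
\begin{equation}\label{pop}
\tilde\E\,\Psi\Psi^\top\preceq\Lambda H,\qquad \tilde\E|p|^2\le\eps B^2,\qquad\tilde P(|p|>B)\le\eps .
\end{equation}
The entries of $\Psi\Psi^\top$ have second moments at most $(4q)^{qm}$ under $P$. This bound, the size of the matrix and the number of calls to Step 2 (see Part B) are all polynomial in $\Phi$. By Chebyshev's inequality, polynomially many simulated points give $\Lambda\|\hat H-H\|\le1$ in all calls, except with probability $0.01$.

\emph{The clean sample.} The statistics are chosen after the adversary has acted, so a uniform bound is needed. Put $\psi=\min\{1,(2-|p|/B)_+\}$. We claim that, except with probability $0.02$, the averages $\E_n$ over the uncontaminated sample satisfy
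\begin{equation}\label{unif}
|(\E_n-\tilde\E)\psi|\le\eps,\qquad|(\E_n-\tilde\E)[\psi\chi p]|\le\eps,\qquad\|(\E_n-\tilde\E)[\psi\Psi\Psi^\top]\|\le1,
\end{equation}
simultaneously for all $W$ with $\|W\|\le2$ and all statistics that the algorithm can use.

The value of $\tau$ belongs to a set of $O(\log(2R/\sigma))$ numbers fixed in advance. Given $\tau$ and the kind and degree of the statistic, the remaining parameter is $\vartheta=(W,\tau b,O_1,\dots,O_{j-1})$, where the matrices are padded with zeros to a fixed size. It lies in the convex set given by
\[
\|W\|\le2,\qquad\|O_l\|\le1,\qquad|\tau b|\le C'(R/\sigma)\sqrt{\log(1/\eps)},
\]
with $C'=C'(\gamma)$, because all the moves in Step 3.2 add up to at most $2Tr_0$. The dimension of this set is polynomial in $\Phi$.

Each scalar entry of the three functions in \eqref{unif} is bounded by $(2B)^q$. It is Lipschitz in $\vartheta$, with a constant of the form $Q(1+|x^0|+|z|)^{2t+1}$, where $\log Q$ is polynomial in $\Phi$. The response does not enter this constant, since $\tau$ is fixed. The logarithm of the mean of the Lipschitz constant is also polynomial in $\Phi$. By Markov's inequality, its sample average is at most $100$ times its mean, except with probability $0.01$. Thus there is a net of parameters, whose cardinality has polynomial logarithm, that approximates all sample and population means within $\eps D^{-q/2}/3$. Hoeffding's inequality and a union bound give the same accuracy at the points of the net, except with probability $0.01$. An entrywise accuracy $\eps D^{-q/2}$ implies \eqref{unif}.

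\emph{Comparison.} Assume all the events above. Let $\psi_i$ be the value of $\psi$ at the $i$-th observation before contamination. By \eqref{pop} and \eqref{unif}, the $\psi_i$ have average at least $1-2\eps$, and
\[
\E_n[\psi\Psi\Psi^\top]\preceq\Lambda H+I\preceq\Lambda\hat H+2I.
\]
So the weights equal to $\psi_i$ at the unchanged observations and to $0$ at the others are feasible. It follows that the computed weights $\alpha_i$ have average at least $1-4\eps$.

Let $\nu_1$ put mass $\alpha_i/n$ at the observed points, and let $\nu_2$ put mass $\psi_i/n$ at the clean points. Both measures satisfy the hypothesis of \eqref{cert}. Both dominate the measure $\nu_0$ with mass $\min\{\alpha_i,\psi_i\}/n$ at the unchanged points, whose total mass is at least $1-7\eps$. By H\"older's inequality, the integrals of $\chi\ip vp$ against $\nu_1-\nu_0$ and $\nu_2-\nu_0$ are at most $\Gamma(7\eps)^{1-1/q}$ in absolute value.

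Next, $\int\chi p\,d\nu_2$ is within $\eps$ of $\tilde\E[\psi\chi p]$, by \eqref{unif}. By \eqref{cert}, \eqref{pop} and H\"older's inequality, $|\tilde\E[(1-\psi)\chi\ip vp]|\le\Gamma\eps^{1-1/q}$. Finally, $|(\tilde\E-\E)[\chi\ip vp]|\le2\eps_12^{m/2}$ by \eqref{rho}. We add these bounds, use $\log(1/\eps)\le q\eps^{-1/q}$, and take the supremum over unit $v$.
\end{proof}

Since $(1+\gamma)(1-1/q)\ge1+3\gamma/4$ and $(30000q)^t\le w^{-\gamma/2}$, the error in Lemma~\ref{l2} is at most $C_2qw^{\gamma/4}\eta$. For small $w_0$ it is therefore at most $\eta$. The next lemma shows that this accuracy preserves the direction of the target.

\begin{lemma}\label{l3}
Suppose that the estimates in Step 3.1 have error at most $\eta$. Then each $O_j$ has at most $1/\eta$ rows. Suppose also that $\omega(b^*,\sigma)\ge w$, $r/2\le|b^*-b|\le r$ and $\sigma\le r/4$. Then the unit vector $\theta=(b^*-b)/|b^*-b|$ satisfies $|U_t\theta^{\otimes t}|\ge4^{-t}$.
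\end{lemma}

\begin{proof}
The matrix $V_jM_jV_j^\top$ is positive semidefinite with trace at most $1$, so it has at most $1/\eta$ eigenvalues above $\eta$. Weyl's inequality gives the first claim.

Let $S=\{|\beta-b^*|^2+s^2\le\sigma^2\}$, let $\E_S$ be the expectation under $\mu$ conditioned on $S$, and put $\bar u=u/|u|$. On $S$ we have
\[
|u|^2\ge t/16,\qquad|u|^2+\tau^2s^2\le(5/4)^2t\le2t,\qquad\ip{\bar u}\theta\ge1/2 .
\]
The last bound holds because $|\beta-b^*|\le|b^*-b|/2$. Since $\sqrt{(2j)!}\le(2t)^j$ and $32e<100$, and since the components outside $S$ contribute a positive semidefinite matrix,
\begin{equation}\label{signal}
M_j\succeq100^{-t}w\,\E_S\big[\bar u^{\otimes j}(\bar u^{\otimes j})^\top\big]\qquad(1\le j\le t).
\end{equation}

Put $\Pi_j=U_j^\top U_j$ and $E_j=\Pi_{j-1}\otimes I_d-\Pi_j=V_j^\top(I-O_j^\top O_j)V_j$. These are orthogonal projections, and
\[
I-\Pi_t=\sum_{j=1}^tE_j\otimes I_d^{\otimes(t-j)}.
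\]
Let $f=E_j\theta^{\otimes j}$. Then $f=V_j^\top V_jf$, $|f|\le1$, and $V_jf$ lies in the span of the eigenvectors discarded at order $j$. Hence $f^\top M_jf\le2\eta+\eta$. By \eqref{signal},
\[
\E_S\ip f{\bar u^{\otimes j}}^2\le3\eta\,100^t/w=3\cdot50^{-t}.
\]
Now let $F=\E_S\bar u^{\otimes t}$, so that $|F|\le1$ and $\ip{\theta^{\otimes t}}F\ge2^{-t}$. By the Cauchy--Schwarz inequality,
\[
|\ip{\theta^{\otimes t}}{(I-\Pi_t)F}|\le\sum_{j=1}^t\E_S\Big|\ip{E_j\theta^{\otimes j}}{\bar u^{\otimes j}}\ip\theta{\bar u}^{t-j}\Big|\le\sqrt3\,t\,50^{-t/2}\le2^{-t-1}.
\]
Thus $|U_t\theta^{\otimes t}|\ge\ip{\Pi_t\theta^{\otimes t}}F\ge2^{-t-1}\ge4^{-t}$.
\end{proof}

The last lemma of this part turns an exponentially small overlap into a constant correlation. It does not depend on the dimension, and it requires no symmetry of the tensor.

\begin{lemma}\label{l4}
Let $L\ge3$, let $\theta\in\R^d$ be a unit vector, and let $U_t$ be any nonzero matrix with $d^t$ columns such that $\|U_t\|_F^2\le L^t|U_t\theta^{\otimes t}|^2$. Then the random vector \eqref{v} satisfies $\ip v\theta>|v|/(3L)$ with probability at least $e^{-16L^2t}$.
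\end{lemma}

\begin{proof}
Put $\Delta=I+(L-1)\theta\theta^\top$ and $U^*=U_t\Delta^{\otimes t}$. For $S\subseteq\{1,\dots,t\}$, let $\Pi_S$ be the tensor product of $\theta\theta^\top$ in the positions in $S$ and $I-\theta\theta^\top$ in the others. Then
\[
\|U^*\|_F^2=\sum_SL^{2|S|}\|U_t\Pi_S\|_F^2 .
\]
The terms with $|S|\le t/2$ add up to at most $L^t\|U_t\|_F^2\le L^{2t}|U_t\theta^{\otimes t}|^2$, which is the term with $|S|=t$. So the sets with $|S|>t/2$ carry at least half of the sum. Consequently there is a position $j$ such that the sets containing $j$ carry at least a quarter of the sum. This position is drawn with probability $1/t$, and we condition on it.

Let $\Pr^*$ be the law under which $\zeta_i=\Delta\zeta_i^*$ for $1\le i\le t$, $i\ne j$, with $\zeta_0$ and the $\zeta_i^*$ independent and standard normal. Then $\Delta v$ is given by \eqref{v} with $U^*$ in place of $U_t$ and $\zeta_i^*$ in place of $\zeta_i$. Therefore
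\[
\E^*|\Delta v|^2=\|U^*\|_F^2,\qquad\E^*\ip{\Delta v}\theta^2\ge\tfrac14\|U^*\|_F^2,\qquad\E^*|\Delta v|^4\le3^t\|U^*\|_F^4 .
\]
The third bound follows by applying $\E|N\zeta|^4\le3\|N\|_F^4$, valid for any matrix $N$, to each of the $t$ Gaussian vectors in turn.

The variable $F=\ip{\Delta v}\theta^2-|\Delta v|^2/8$ has mean at least $\|U^*\|_F^2/8$, and $|F|\le|\Delta v|^2$. Hence $\Pr^*(F>0)\ge(\E^*F)^2/\E^*F^2\ge3^{-t}/64$. When $F>0$,
\[
L^2\ip v\theta^2=\ip{\Delta v}\theta^2>|\Delta v|^2/8\ge|v|^2/8 .
\]
Changing the sign of $\zeta_0$ changes the sign of $v$. So the event $\mathcal A=\{\ip v\theta>|v|/(3L)\}$ has $\Pr^*(\mathcal A)\ge3^{-t}/128$.

It remains to return to the original law. With $Q=\sum_i\ip{\zeta_i^*}\theta^2$, the likelihood ratio is
\[
\frac{d\Pr}{d\Pr^*}=L^{t-1}e^{-(L^2-1)Q/2}\ge e^{-L^2Q/2}.
\]
Since $\E^*e^{Q/4}\le2^{t/2}$, we have $\Pr^*(Q>30t)\le2^{t/2}e^{-7.5t}\le3^{-t}/256$. Thus the unconditional probability of $\mathcal A$ is at least $t^{-1}3^{-t}e^{-15L^2t}/256$, which is at least $e^{-16L^2t}$ because $L^2\ge9$.
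\end{proof}

\subsection*{Part B: Proof of Proposition \ref{p1}}

\emph{Cost.} There are $J=O(\log(2R/\sigma))$ rounds. Each starts with at most $1/\eta$ points, and the list is multiplied $T$ times by at most $2+e^{16L^2t}\log(100TJ/w)$. Since $T$ and $L$ are constants and $t\le a\log(1/w)$, the number of calls to Step 2 is polynomial in $\Phi$. Each call is a semidefinite program in $n$ variables, with matrices of order at most $D^{q/2}$ and polynomially bounded entries. Its feasible set contains a small cube, because the right side of \eqref{constraint} is at least $2I$. It can therefore be solved to the required accuracy in polynomial time.

\emph{Targets.} Assume the event of Lemma~\ref{l2}, so that all errors are at most $\eta$. Among the points $b^*$ with $|b^*|\le R$ and $\omega(b^*,\sigma)\ge w$, choose a maximal family with mutual distances greater than $2\sigma$, and call its members targets. The sets that define $\omega(b^*,\sigma)$ are disjoint for different targets, so there are at most $1/w$ targets. We show by induction that at the start of round $k$ each target is within $2^{-k}r_0$ of the list. This holds for $k=0$. Note that every radius $r$ used by the algorithm is at least $4\sigma$.

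\emph{One stage.} Let a target $b^*$ be at distance $\delta\le r$ from a point $b$ of the list. If $\delta<r/2$, then $\delta\le\lambda r$, and $b$ is kept. Otherwise Lemma~\ref{l3} and \eqref{eta} give
\[
\|U_t\|_F^2\le1/\eta\le e^{Kt}\le L^t|U_t\theta^{\otimes t}|^2 .
\]
By Lemma~\ref{l4}, except with conditional probability $w/(100TJ)$, one of the draws of Step 3.2 has $\ip v\theta>\kappa|v|$. The corresponding new point $b'$ satisfies
\[
|b^*-b'|^2\le\delta^2-\kappa^2r\delta+\kappa^2r^2/4\le r^2-\kappa^2r^2/4=\lambda^2r^2 .
\]
The failure probabilities, over all targets and stages, add up to at most $0.01$. Outside this event, each target is within $r=2^{-k}\lambda^Tr_0$ of the list when Step 3.3 of round $k$ begins.

\emph{Pruning.} If $b$ is within $r$ of a target, then $\E\chi=\int\varphi\,d\mu\ge we^{-t}\ge4\eta$, as in the proof of Lemma~\ref{l3}. So $b$ passes the test. Conversely, a point $b$ that passes the test has
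\[
2\eta\le\int\varphi\,d\mu\le\omega(b,Ar)+e^{-A^2t/2}\le\omega(b,Ar)+\eta ,
\]
by \eqref{eta}. Hence $\omega(b,Ar)\ge\eta$. The sets that define $\omega(b,Ar)$ are disjoint for points more than $2Ar$ apart, so the pruned list has at most $1/\eta$ elements. Together with Lemma~\ref{l3}, this shows that the run is not abandoned. By maximality, each target is within $(2A+1)r\le2^{-k-1}r_0$ of the pruned list, which completes the induction.

\emph{Conclusion.} In the last pruning step, $r<8\sigma$. So every $b^*$ with $|b^*|\le R$ and $\omega(b^*,\sigma)\ge w$ is within $8(2A+1)\sigma+2\sigma$ of the list. Every $b$ in the list has $\omega(b,8A\sigma)\ge\eta\ge w^{1+\gamma}$, and there are at most $1/\eta$ such points. Returning to the original $\sigma$ and the original norm costs a factor of at most $4$. This gives (i)--(iii) with $C_1=100A$, with probability at least $0.84$. \qed

\subsection*{Part C: Proof of Proposition \ref{p2}}

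We continue in the new coordinates and on the same event. By (i) and (ii), there is $C_3=C_3(\gamma)$ such that each $\beta_g$ is within $C_3\sigma$ of the list, and each point of the list is within $C_3\sigma$ of some $\beta_g$. Keep a maximal subset of the list with mutual distances greater than $2C_3\sigma$. If the separation constant $C$ is large enough, this subset contains exactly one point near each $\beta_g$.

Let $b$ be the point near $\beta_g$, and take
\[
\tau=\frac{\{\gamma\log(1/\eps)\}^{1/2}}{2(C_3+1)\sigma}.
\]
Use Step 2 to compute estimates $\hat a_0$ of $\E\cos\phi$ and $\hat a_1$ of $\E[x\sin\phi]$, and return
\[
\hat\beta_g=b+\frac{\hat a_1}{\tau\hat a_0}.
\]

In group $g$ we have $\varphi\ge\eps^{\gamma/8}$, so that $\varphi_g:=\pi_g\int\varphi\,d\mu_g\ge w\eps^{\gamma/8}$. In every other group $|u|\ge2\{\log(1/\eps)\}^{1/2}$, if $C$ is large enough. There $(1+|u|)\varphi\le2e^{-|u|^2/4}\le2\eps$. Lemmas~\ref{l1} and~\ref{l2} give
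\[
\hat a_0=\varphi_g+e_0,\qquad\hat a_1=\varphi_g\,\tau(\beta_g-b)+e_1,\qquad|e_0|,|e_1|\le C_4\,\eps^{1-\gamma/8},
\]
with $C_4=C_4(\gamma)$. Since $\eps^{1-\gamma/4}/w\le c^{3/4}$, we have $|e_0|\le\varphi_g/2$ for small $c$. Therefore
\[
|\hat\beta_g-\beta_g|=\frac{|e_1/\tau-e_0(\beta_g-b)|}{\hat a_0}\le2C_4\Big(\frac1\tau+C_3\sigma\Big)\frac{\eps^{1-\gamma/4}}w .
\]
As $1/\tau$ is at most a constant multiple of $\sigma$, this is the required bound. \qed

\subsection*{Part D: Preliminary results in view of Proposition \ref{p3}}

Parts D and E do not depend on the previous ones and use their own notation. Densities, inner products of functions and norms $\|\cdot\|_p$ refer to the standard normal law of $(x,y)\in\R^{d+1}$. Let $h_0,h_1,\dots$ be the orthonormal Hermite polynomials. For $|\beta|<1$, the regression with $\Sigma=I$, slope $\beta$ and $s=(1-|\beta|^2)^{1/2}$ has, by Mehler's formula, the density
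\begin{equation}\label{mehler}
f_\beta=\sum_{n\ge0}|\beta|^nh_n(\beta^\top x/|\beta|)\,h_n(y),\qquad\|f_\beta\|_2=(1-|\beta|^2)^{-1/2}.
\end{equation}
The $n$-th term is a homogeneous polynomial of degree $n$ in $\beta$. We write $F^{>N}$ for the part of a function $F$ whose Hermite degree in $x$ exceeds $N$, and $\|\nu\|$ for the total mass of $|\nu|$.

\begin{lemma}\label{l5}
For $0\le n\le N$ there is a signed measure $\lambda_n$ on $[-1,1]$ with $\|\lambda_n\|\le N^n/n!$, such that $\int\theta^l\,d\lambda_n(\theta)$ equals $1$ for $l=n$ and $0$ for the other $l\in\{0,\dots,N\}$.
\end{lemma}

\begin{proof}
Consider a polynomial of degree at most $N$ that is bounded by $1$ on $[-1,1]$. By V.~A.~Markov's coefficient theorem \citep{Nat64}, its coefficient of $\theta^n$ is bounded in absolute value by that of the Chebyshev polynomial of degree $N$ or $N-1$, according to parity. The latter is at most $N^n/n!$ in absolute value. Now apply the Hahn--Banach and Riesz theorems to this coefficient functional.
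\end{proof}

\begin{lemma}\label{l6}
Let $|f|\le1$, let $F$ be square integrable under $N_2(0,I)$, and put $F_v(x,y)=F(v^\top x,y)$. If $v$ is uniform on the unit sphere, then
\[
\E_v|\ip f{F_v^{>N}}|\le(N/d)^{N/4}\|F\|_2 .
\]
\end{lemma}

\begin{proof}
Write $F=\sum_lh_l(\cdot)F_l(y)$, and let $f_{[l]}$ be the part of $f$ of Hermite degree $l$ in $x$. Then $\ip f{F_v^{>N}}=\sum_{l>N}\ip{v^{\otimes l}}{S_l}$, for tensors $S_l$ that do not depend on $v$ and satisfy $|S_l|\le\|f_{[l]}\|_2\|F_l\|_2$. If $v'$ is an independent copy of $v$, then
\[
\E\ip{v^{\otimes l}}{S_l}^2\le|S_l|^2\,\big\|\E\,v^{\otimes l}(v^{\otimes l})^\top\big\|_F=|S_l|^2\big(\E\ip v{v'}^{2l}\big)^{1/2}.
\]
For $l\ge N$,
\begin{equation}\label{sphere}
\E\ip v{v'}^{2l}\le\E\ip v{v'}^{2N}\le\frac{1\cdot3\cdots(2N-1)}{d^N}\le(N/d)^N .
\end{equation}
Summing over $l$ and applying the Cauchy--Schwarz inequality gives the claim.
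\end{proof}

\subsection*{Part E: Proof of Proposition \ref{p3}}

The other components will cancel the Hermite coefficients of the target up to a degree $k$, and the outliers will cancel them from there up to a much larger degree $N$.

Put $m=32(2M+1)$ and $p=2M+2$. Choose $\delta\in(0,1/8]$ so small that
\[
3em\,e^{2m}\le e^{1/(4\delta)},\qquad e^{8pm^2}p^{m/2}\le e^{1/(4\delta)}.
\]
Let $w$ be small, and set
\[
k=\lfloor\delta\log(1/w)\rfloor,\qquad N=mk,\qquad d=\lceil e^{1/(4\delta)}\rceil N,\qquad\rho=(1-w^2)^{1/2}.
\]
Then $e^{k/(4\delta)}\le w^{-1/4}$. Also $k\ge(\delta/2)\log(1/w)$, so that
\begin{equation}\label{small}
(N/d)^{N/4}\le e^{-mk/(16\delta)}\le w^{2M+1}.
\end{equation}

\emph{The other components.} Let $\varsigma$ be the image of $\sum_{n\le k}(2\rho)^n\lambda_n$ under $\theta\mapsto\theta/2$. Its $l$-th moment is $\rho^l$ for $l\le k$ and $0$ for $k<l\le N$, and $\|\varsigma\|\le e^{2N}$. Let $\mathcal K(u,v)$ be the reproducing kernel of the polynomials of degree at most $k$ on the unit sphere, for the uniform law $dv$. By rotation invariance, $|\mathcal K|$ is bounded by the dimension of this space, which is at most
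\[
\binom{d+k}k\le\big(3em\,e^{1/(4\delta)}\big)^k .
\]
Let $\nu_u$ and $\nu_0$ be the images under $(r,v)\mapsto rv$ of $\varsigma(dr)\,\mathcal K(u,v)\,dv$ and of $|\varsigma|(dr)\,dv/\|\varsigma\|$, respectively. Then $\nu_0$ is a rotation-invariant probability law on $\{|\beta|\le1/2\}$, and the choice of $\delta$ gives
\begin{equation}\label{dom}
|\nu_u|\le w^{-1/2}\nu_0 .
\end{equation}
For a homogeneous polynomial $F$ of degree $n$, the integral $\int F\,d\nu_u$ equals $F(\rho u)$ if $n\le k$, and $0$ if $k<n\le N$. In particular $\nu_u$ has total signed mass $1$.

Give $\beta$ the law
\[
\tfrac12\delta_0+\tfrac12\nu_0+w(\delta_{\rho u}-\nu_u),
\]
where $\delta_\beta$ is the point mass at $\beta$, and put $s=(1-|\beta|^2)^{1/2}$. By \eqref{dom} this defines a probability law $\mu_u$ that satisfies (i). The corresponding model has density
\[
f^{(u)}=f_*+w\Big(f_{\rho u}-\int f_\beta\,d\nu_u\Big)\ge\frac12,\qquad\text{where } f_*=\frac12+\frac12\int f_\beta\,d\nu_0 .
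\]

\emph{The outliers.} Put $L=4m\sqrt k$. For $k<n\le N$, define a function of one variable by
\[
a_n(\zeta)=\sqrt{n!}\,L^{-n}\int e^{L\theta\zeta-L^2\theta^2/2}\,d\lambda_n(\theta).
\]
The generating function of the Hermite polynomials shows that $a_n$ is $h_n$ plus terms of degree greater than $N$. Since $n!\ge(n/e)^n$ and $N/(L\sqrt n)\le1/4$,
\[
\sqrt{n!}\,L^{-n}\|\lambda_n\|\le\Big(\frac{N\sqrt e}{L\sqrt n}\Big)^n\le2^{-n}.
\]
Hence $\|a_n\|_1\le2^{-n}$ and $\|a_n\|_p\le2^{-n}e^{pL^2/2}$. Put
\[
A_u=\sum_{k<n\le N}\rho^na_n(u^\top x)\,h_n(y).
\]
This function has mean zero. By \eqref{hyper} and the choice of $\delta$,
\[
\|A_u\|_1\le2^{-k},\qquad\|A_u\|_p\le e^{8pm^2k}p^{mk/2}\le w^{-1/4}.
\]

The function $g_u=f^{(u)}-wA_u$ has mean $1$. It can be negative only where $2w|A_u|\ge1$, and its negative part is at most $(2w|A_u|)^p$. So its negative part has mean at most $(2w^{3/4})^p\le w^{M+1}$. Let $Q_u$ be the law whose density is the normalized positive part of $g_u$. This density is within $2w^{M+1}$ of $g_u$ in the norm $\|\cdot\|_1$. The total variation distance from $Q_u$ to the model is therefore at most
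\[
\tfrac12w2^{-k}+w^{M+1}\le w^{1+\delta\log2}+w^2\le w^{1+\delta/2}.
\]
This proves (ii) with $\gamma=\delta/2$.

\emph{The queries.} By \eqref{mehler} and the moments of $\nu_u$, the function $f_{\rho u}-\int f_\beta\,d\nu_u$ has no terms of degree at most $k$ in $x$. Its terms of degree $k<n\le N$ are those of $A_u$. Hence
\[
g_u-f_*=w\Big(f_{\rho u}^{>N}-A_u^{>N}-\int f_\beta^{>N}\,d\nu_u\Big).
\]
Let $u$ be uniform and fix $f$ with $|f|\le1$. We apply Lemma~\ref{l6} to each of the three terms, using \eqref{dom} and the rotation invariance of $\nu_0$ for the third. We have $\|f_{\rho u}\|_2=1/w$, $\|A_u\|_2\le w^{-1/4}$, and $\|f_\beta\|_2\le2$ on the support of $\nu_0$. With \eqref{small},
\[
\E_u|\ip f{g_u-f_*}|\le w\big(w^{-1}+w^{-1/4}+2w^{-1/2}\big)w^{2M+1}\le2w^{2M+1}.
\]
By Markov's inequality, $|\ip f{g_u-f_*}|\le w^M/2$ except with probability $4w^{M+1}$. On that event $\ip f{f_*}$ is within $w^M/2+2w^{M+1}\le w^M$ of $\E_{Q_u}f$.

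Now fix the random choices of the algorithm, and answer each query $f$ by $\ip f{f_*}$. The queries and the output then do not depend on $u$. All the answers are valid for $Q_u$, except with probability $4w$. A fixed vector $b$ can be within $1/2$ of $\rho u$ only if $b\ne0$ and $\ip u{b/|b|}\ge1/2$. By \eqref{sphere}, this has probability at most $(4N/d)^N$. Since $d/N\ge e^2$, this is at most $(N/d)^{N/4}\le w^{2M+1}$. So the output contains such a vector with probability at most $w^{M+1}$.

Consider, for each $u$, the oracle that answers $\ip f{f_*}$ when this answer is valid and $\E_{Q_u}f$ otherwise. Averaged over $u$ and over its own random choices, the algorithm succeeds against this oracle with probability at most $5w$. The same bound therefore holds for some $u$, which is (iii). \qed

\end{document}
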